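\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bx}{{\bm x}}
\newcommand{\bk}{{\bm k}}
\newcommand{\bv}{{\bm v}}
\newcommand{\bc}{{\bm c}}
\newcommand{\bK}{{\bm K}}
\newcommand{\bG}{{\bm\Gamma}}
\newcommand{\bX}{{\bm X}}
\newcommand{\bY}{{\bm Y}}
\newcommand{\bM}{{\bm M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
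\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sG}{\mathsf{G}}

\title{\large\bf ABSENCE OF FRAGILE TOPOLOGY AND THE EXISTENCE OF\\ SYMMETRIC WANNIER BASES IN CENTROSYMMETRIC PLANAR MEDIA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Consider the operator $H=-\Delta+V$ on $\R^2$, where $V$ is real, bounded, periodic and even; linear deformations of square lattice potentials are examples. We prove that the spectral subspace below any gap of $H$ has an orthonormal basis of real, exponentially localized Wannier functions, each of which is even or odd about a center of inversion. Hence the fragile topological phases protected by inversion and time reversal, which exist in tight-binding models, never occur as the full set of bands below a gap. In particular, when exactly two bands lie below a gap their Euler number vanishes, and the Dirac points between them have no global topological protection. There is no smallness or genericity assumption, and the results hold for divergence form operators with bounded measurable coefficients. The main step is an inequality between the numbers of even Floquet-Bloch states at the four half-periods, which we prove by applying the Borsuk-Ulam theorem to nodal domains.
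\end{abstract}

\section{Introduction}

The band structure of a periodic medium carries local and global information. The local information concerns the points where dispersion surfaces touch, and it governs the motion of wavepackets. The global information concerns the Floquet-Bloch states over the whole Brillouin zone. It decides which touchings can be removed, and whether a group of bands can be described by localized orbitals.

Chaban and Weinstein \cite{CW} studied the local question for square lattice potentials, whose dispersion surfaces touch quadratically over the quasimomentum $\bM=(\pi,\pi)$ \cite{KMOW}. They proved that a typical small linear deformation splits such a point into two Dirac points. They also raised the question of large deformations, under which the two points might collide and annihilate \cite[Section 1.4]{CW}. In general a deformed medium keeps only two symmetries besides translations: inversion $\cP$ and complex conjugation $\cC$. The symmetry $\cC$ forces Chern numbers to vanish, but a finer invariant survives. The product $\cP\cC$ makes the Floquet-Bloch states real, so an isolated, orientable pair of bands has an {\it Euler number}. If this number is nonzero, the Dirac points between the two bands cannot all annihilate while the pair stays isolated \cite{APY}. The two Dirac points of \cite{CW} have equal winding numbers, which makes them natural candidates for such protection.

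A nonzero Euler number is a basic example of {\it fragile topology} \cite{PWV}. This is an obstruction to localized Wannier functions that respect the symmetry of the crystal, and it disappears when suitable trivial bands are added. Fragile insulators are easy to build from matrix models \cite{PWV,APY,SEB}. One may ask whether the occupied states of a differential operator can form one.

{\it In this paper we prove that they cannot, for scalar planar operators with the symmetries $\cP$ and $\cC$. Below every gap, the spectral subspace has an exponentially localized Wannier basis which respects both symmetries. The main results are Theorems \ref{thm:count} and \ref{thm:wannier}; the consequences for Dirac points are Corollaries \ref{cor:euler} and \ref{cor:square}.}

\subsection{Summary of results}

We consider
\begin{equation}\label{eq:L}
L=\varrho^{-1}\bigl(-\nabla\cdot A\nabla+V\bigr)\quad\text{on }\R^2,
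\end{equation}
with real coefficients which are $\Z^2$-periodic and even. Other lattices reduce to $\Z^2$ by a linear change of variables. This class contains the deformed operators $-\nabla\cdot(T^{\mathsf T}T)^{-1}\nabla+V$ of \cite{CW}, for every invertible $T$. It also contains both polarizations of a centrosymmetric dielectric photonic crystal.

Fix an energy $E$. At each of the four half-periods $\bG,\bX,\bY,\bM$, the Floquet-Bloch states can be chosen even or odd. Let $N_+(\bK)$ be the number of even states at $\bK$ with energy below $E$. Theorem \ref{thm:count} states that
\begin{equation}\label{eq:intro}
N_+(\bG)\le 1+N_+(\bX)+N_+(\bY)+N_+(\bM),
\end{equation}
and that each of the other three numbers is at most the sum of the remaining three. No gap is needed here.

The idea of the proof is as follows. Even functions at the four half-periods all live on one sphere. With at most one exception, the nodal domains of such a function are topologically small. On a small domain, the function can be multiplied by constants so as to acquire the quasimomentum of another half-period. We choose these constants continuously, in a way that preserves the total energy, and apply the Borsuk-Ulam theorem. The exceptional domain accounts for the $1$ in \eqref{eq:intro}.

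Now let $E$ lie in a gap, above $n$ bands. The inequalities, together with a congruence, exclude every fragile phase which can be detected from parities. A second nodal argument excludes those which cannot. This gives Theorem \ref{thm:wannier}: there are real, exponentially decaying functions $w_1,\dots,w_n$, each even or odd about a center of inversion, whose translates form an orthonormal basis of the spectral subspace below $E$.

\subsection{Earlier work and further discussion}

Kohn \cite{Ko} constructed symmetric, exponentially localized Wannier functions for centrosymmetric potentials in one dimension. Des Cloizeaux \cite{dC} treated a single isolated band of a centrosymmetric crystal in higher dimensions, and Nenciu \cite{Ne} obtained exponential localization for a single band without inversion symmetry. For groups of bands in two and three dimensions, Panati \cite{Pa} showed that time reversal removes the obstruction to localization; real Wannier functions are constructed in \cite{FMP}. These results on groups of bands make no claim about point symmetry. They apply to any isolated group, and in that generality symmetric Wannier functions need not exist \cite{Br,PWV}. Fragile groups of higher bands have been found numerically even in dielectric photonic crystals \cite{dP}. Theorem \ref{thm:wannier} concerns the group of {\it all} bands below a gap. We know of no earlier result of this kind for $n\ge2$ in the plane.

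Recent rigorous work on degeneracies and band edges is largely local or generic; see \cite{Dr,LW,TY}. Nodal sets have been used to study the lowest eigenvalue at half-integer flux \cite{HHOO}, and the lowest Floquet eigenvalue in the presence of a reflection \cite{HHN}. Theorem \ref{thm:count} holds at all energies.

Several ingredients come from elsewhere. The integers $m_\bc$ of Section \ref{sec:parity}, and the criterion $\sum|m_\bc|>n$ for fragile topology, are known in the physics literature \cite{SEB,HAY}. So, in substance, is the classification in Proposition \ref{prop:class}; see \cite{APY,HAY}. Lov\'asz and Schrijver \cite{LS} combined a Borsuk-type theorem with nodal domains to bound an eigenvalue multiplicity on graphs. The function $\zeta$ of Section \ref{sec:median} is a version of the three-point quasi-state of Aarnes \cite{Aa}. The alternation argument of Section \ref{sec:pure} follows Fan \cite{Fa}.

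\subsection{Limitations}

Planarity is essential to Theorem \ref{thm:count}. For two decoupled copies of a planar medium, and $E$ just above the bottom of the spectrum, the left side of \eqref{eq:intro} is $2$ and the right side is $1$.

Three questions remain open. First, we make the Wannier functions symmetric under inversion only, even if the medium has further rotations or reflections. Second, we need a gap in the spectrum, and do not treat bands which are disjoint but overlap in energy. Third, the deformation which removes the Dirac points in Corollary \ref{cor:euler} is nonlocal. We do not show that it can be carried out by changing the coefficients of $L$.

\subsection{Outline}

Section \ref{sec:FB} recalls Floquet-Bloch theory. Section \ref{sec:media} introduces parities, Wannier bases and the real Bloch bundle. Section \ref{sec:results} states the results. Section \ref{sec:setup} contains the topological set-up, and Sections \ref{sec:pf1} and \ref{sec:pf2} prove the two theorems. Section \ref{sec:dirac} treats Dirac points. The appendices prove two facts about bundles.

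\subsection{Notation and conventions}

We write $\Omega=[-\frac12,\frac12]^2$ and $\T^*=\R^2/2\pi\Z^2$, and
\[
\cP\phi(\bx)=\phi(-\bx),\qquad \cC\phi=\overline\phi .
\]
The group of maps $\bx\mapsto\pm\bx+\bv$, with $\bv\in\Z^2$, is denoted by $G$. Modulo $\Z^2$, its centers of inversion form the set $\cZ=\{0,\frac12\}^2$. The half-periods are
\[
\cK=\{\bG,\bX,\bY,\bM\}=\{(0,0),(\pi,0),(0,\pi),(\pi,\pi)\}\subset\T^* .
\]
All $L^2$ inner products carry the weight $\varrho$. We use the Borsuk-Ulam theorem in the following form: if there is a continuous odd map from the unit sphere of $\R^N$ to $\R^d\setminus\{0\}$, then $N\le d$.

\section{Floquet-Bloch theory}\label{sec:FB}

Throughout, the coefficients in \eqref{eq:L} satisfy:
\begin{itemize}
\item[(H1)] The symmetric matrix $A$ and the scalars $V$, $\varrho$ are real, bounded and measurable. Both $A$ and $\varrho$ are bounded below by a positive constant.
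\item[(H2)] $A$, $V$ and $\varrho$ are $\Z^2$-periodic and even.
\end{itemize}
The operator $L$ is defined by its quadratic form and is self-adjoint in $L^2(\R^2)$. See \cite{Ku} for the facts below.

Let $L^2_\bk$ be the space of locally square integrable functions with $\phi(\bx+\bv)=e^{i\bk\cdot\bv}\phi(\bx)$ for $\bv\in\Z^2$. We identify it with $L^2(\Omega)$ by restriction. The transform
\begin{equation}\label{eq:bloch}
\hat f(\bk)=\sum_{\bv\in\Z^2}e^{i\bk\cdot\bv}f(\cdot-\bv)
\end{equation}
decomposes $L$ into a direct integral of operators $L_\bk$ in $L^2_\bk$, each with compact resolvent. For a fixed $E\in\R$, the form of $L_\bk-E$ is
\begin{equation}
Q(\phi)=\int_\Omega A\nabla\phi\cdot\overline{\nabla\phi}+(V-E\varrho)|\phi|^2\,{\rm d}\bx,\qquad \phi\in H^1_{\rm loc}\cap L^2_\bk .
\end{equation}
We have $Q(\phi)\ge0$ whenever $\phi$ is orthogonal to all eigenfunctions of $L_\bk$ with eigenvalue below $E$.

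Suppose $E\notin{\rm spec}(L)$. Then the number $n$ of eigenvalues of $L_\bk$ below $E$ does not depend on $\bk$, and we say that {\it $E$ lies in a gap above $n$ bands}. We assume $n\geq1$. Let $\Pi$ and $\Pi(\bk)$ be the spectral projections of $L$ and $L_\bk$ onto $(-\infty,E)$. The map $\bk\mapsto\Pi(\bk)$ is periodic and real-analytic, because $e^{-i\bk\cdot\bx}L_\bk e^{i\bk\cdot\bx}$ is given by an analytic family of forms with fixed domain.

\section{Centrosymmetric media}\label{sec:media}

\subsection{Parities}\label{sec:parity}

For $\bK\in\cK$, let $\cX_\pm(\bK)$ be the space of real functions $\phi\in H^1_{\rm loc}\cap L^2_\bK$ with $\cP\phi=\pm\phi$. Let $N_\pm(\bK)$ be the number of eigenvalues of $L_\bK$ below $E$, with multiplicity, whose eigenfunctions lie in $\cX_\pm(\bK)$. By the min-max principle, it is the largest dimension of a subspace of $\cX_\pm(\bK)$ on which $Q$ is negative definite.

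If $\phi\in\cX_\pm(\bK)$, then $|\phi|\in\cX_+(\bG)$ and $Q(|\phi|)=Q(\phi)$. Hence
\begin{equation}\label{eq:ground}
N_+(\bG)\ge1\quad\text{as soon as some } N_\pm(\bK)\geq1 .
\end{equation}

When $E$ lies in a gap above $n$ bands, we have $N_+(\bK)+N_-(\bK)=n$. We then set
\begin{equation}\label{eq:m}
\chi(\bK)=N_+(\bK)-N_-(\bK),\qquad m_\bc=\frac14\sum_{\bK\in\cK}e^{2i\bK\cdot\bc}\chi(\bK),\quad \bc\in\cZ .
\end{equation}
The factors $e^{2i\bK\cdot\bc}$ are signs. Fourier inversion gives
\begin{equation}\label{eq:inv}
\chi(\bK)=\sum_{\bc\in\cZ}e^{2i\bK\cdot\bc}m_\bc,\qquad \sum_{\bc}m_\bc^2=\frac14\sum_\bK\chi(\bK)^2 .
\end{equation}
Moving the origin to $\bc\in\cZ$ preserves (H1) and (H2). It multiplies the parity of every state at $\bK$ by $e^{2i\bK\cdot\bc}$.

\subsection{Symmetric Wannier bases}

\begin{definition}\label{def:W}
A {\it symmetric Wannier basis} of ${\rm Ran}\,\Pi$ consists of real functions $w_1,\dots,w_n$ such that:
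\begin{enumerate}
\item the translates $w_j(\cdot-\bv)$, $\bv\in\Z^2$, form an orthonormal basis of ${\rm Ran}\,\Pi$;
\item $e^{a|\bx|}w_j\in L^2(\R^2)$ for some $a>0$;
\item $w_j(2\bc_j-\bx)=p_jw_j(\bx)$ for some center $\bc_j\in\cZ$ and parity $p_j=\pm1$.
\end{enumerate}
\end{definition}

\subsection{The real Bloch bundle}

The antiunitary involution $\cP\cC$ preserves ${\rm Ran}\,\Pi(\bk)$. Its fixed vectors form a real space $\cV_\bk$ of dimension $n$, and these spaces form a vector bundle $\cV$ over $\T^*$. The map $\cP:\cV_\bk\to\cV_{-\bk}$ is an involution.

By a {\it $\cP$-bundle} we mean any real vector bundle over $\T^*$ with a linear involution $\cP$ covering $\bk\mapsto-\bk$. Isomorphisms are required to commute with $\cP$. For a $\cP$-bundle, $N_\pm(\bK)$ denotes the multiplicity of $\pm1$ as an eigenvalue of $\cP$ on the fiber at $\bK\in\cK$. For $\cV$ this agrees with the definition above.

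Let $f$ be real, with $f(2\bc-\bx)=pf(\bx)$. From \eqref{eq:bloch},
\begin{equation}\label{eq:sym}
\cC\hat f(\bk)=\hat f(-\bk),\qquad \cP\hat f(\bk)=p\,e^{-2i\bk\cdot\bc}\hat f(-\bk).
\end{equation}
Put $\theta_{+}=1$ and $\theta_{-}=i$. Then $s(\bk)=\theta_p\,e^{i\bk\cdot\bc}\hat f(\bk)$ is fixed by $\cP\cC$ and satisfies
\begin{equation}\label{eq:frame}
s(\bk+2\pi\bv)=e^{2\pi i\bv\cdot\bc}s(\bk),\qquad \cP s(\bk)=p\,s(-\bk).
\end{equation}
Let $\cL_{\bc,p}$ be the $\cP$-bundle of rank one defined by a frame obeying \eqref{eq:frame}. Its parity at $\bK$ is $p\,e^{2i\bK\cdot\bc}$. So its invariants \eqref{eq:m} are $p$ at the center $\bc$, and $0$ at the other centers.

\begin{proposition}\label{prop:frames}
${\rm Ran}\,\Pi$ has a symmetric Wannier basis with centers $\bc_j$ and parities $p_j$ if and only if $\cV\cong\bigoplus_j\cL_{\bc_j,p_j}$.
\end{proposition}

\begin{proposition}\label{prop:class}
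\begin{enumerate}
\item For every $\cP$-bundle, $\sum_{\bK}N_-(\bK)$ is even.
\item Let two $\cP$-bundles of rank $n$ have the same numbers $N_\pm(\bK)$. If $n=1$, or if both parities occur at some half-period, then the bundles are isomorphic.
\end{enumerate}
\end{proposition}

\noindent These are proved in Appendices \ref{app:frames} and \ref{app:class}, respectively.

\section{Main results}\label{sec:results}

Assume (H1) and (H2).

\subsection{Even states at the half-periods}

\begin{theorem}\label{thm:count}
{\rm (Inequalities for the numbers of even states.)} For every $E\in\R$,
\begin{align}
N_+(\bG)&\le1+N_+(\bX)+N_+(\bY)+N_+(\bM),\\
N_+(\bK)&\le\sum_{\bK'\in\cK\setminus\{\bK\}}N_+(\bK')\qquad\text{for }\bK=\bX,\bY,\bM .
\end{align}
The same inequalities hold when parity is measured about any other center of inversion.
\end{theorem}

\noindent The constant $1$ is needed when $E$ is just above the bottom of the spectrum.

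\subsection{The bands below a gap are never fragile}

\begin{theorem}\label{thm:wannier}
{\rm (Existence of symmetric Wannier bases.)} Let $E$ lie in a gap above $n$ bands. Then the numbers $m_\bc$ are integers,
\begin{equation}\label{eq:atomic}
\sum_{\bc\in\cZ}|m_\bc|\le n,
\end{equation}
and ${\rm Ran}\,\Pi$ has a symmetric Wannier basis. In any such basis, $m_\bc$ is the number of even functions centered at $\bc$ minus the number of odd ones.
\end{theorem}

\begin{remark}
The contrapositive of \eqref{eq:atomic} is a test for the absence of a gap. If the parities of the lowest $n$ states at the four half-periods give $\sum|m_\bc|>n$, then there is no gap between bands $n$ and $n+1$.
\end{remark}

\subsection{Dirac points}

Suppose $n=2$ and $\cV$ is oriented. In a local oriented orthonormal frame of $\cV$, the operator $L_\bk$ is a real symmetric matrix $h_0I+h_1\sigma_1+h_3\sigma_3$, where $\sigma_1,\sigma_3$ are the real Pauli matrices. The two bands touch where $(h_1,h_3)=0$. The {\it index} of an isolated touching is the winding number of $(h_1,h_3)$ around it. A Dirac point has index $\pm1$. The quadratic degeneracy of \cite{KMOW} has index $\pm2$, and the two Dirac points into which it splits have equal indices.

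\begin{corollary}\label{cor:euler}
Let $E$ lie in a gap above $n$ bands.
\begin{enumerate}
\item There is a continuous path of self-adjoint operators starting at $L$, all commuting with $G$ and $\cC$ and having a gap at $E$, at the end of which the $n$ bands are pairwise disjoint.
\item If $n=2$ and $\cV$ is orientable, then its Euler number is zero. If in addition the two bands touch at finitely many points, then the indices of these points sum to zero.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:square}
{\rm (Large deformations of square lattice media.)} Let $V$ be real, bounded, $\Z^2$-periodic and invariant under rotation by $\pi/2$. Suppose that the two lowest states of $-\Delta+V$ at $\bM$ have rotation eigenvalues $\pm i$, as at a quadratic degeneracy of \cite{KMOW}. Let $T_s$, $0\le s\le1$, be a path of invertible matrices with $T_0=I$, such that every operator $-\nabla\cdot(T_s^{\mathsf T}T_s)^{-1}\nabla+V$ has a gap between its second and third bands. Then, for every $s$, the lowest two bands have a Wannier basis consisting of two even functions, centered at $(\frac12,0)$ and $(0,\frac12)$. In particular, their bundle $\cV$ is not orientable.
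\end{corollary}

\noindent In this setting the sign of an index is reversed by transport around some loop in $\T^*$. This is why the equal indices of the two emergent Dirac points do not obstruct their removal.

\section{Set-up for the proofs}\label{sec:setup}

\subsection{A sphere carrying all even states}

Let $\Sigma$ be the quotient of $\R^2$ by the maps $\bx\mapsto\pm\bx+2\bv$, $\bv\in\Z^2$. It is a topological sphere. Integer translations induce an area-preserving action of $\sG=\Z^2/2\Z^2$ on $\Sigma$. Each nonzero $g\in\sG$ fixes exactly two points, namely the images of $g/2+\Z^2$. The other two nonzero elements exchange these points. In particular, no point is fixed by all of $\sG$.

The elements of $\cX_+(\bK)$ are functions on $\Sigma$ with $\phi(gy)=e^{i\bK\cdot g}\phi(y)$. Put $\cK'=\{\bX,\bY,\bM\}$. The functions $\cos\pi x_1$, $\cos\pi x_2$ and $\sin\pi x_1\sin\pi x_2$ have no common zero. Dividing them by the square root of the sum of their squares, we obtain continuous functions
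\begin{equation}\label{eq:omega}
\omega_{\bK'}\in\cX_+(\bK'),\quad \bK'\in\cK',\qquad \sum_{\bK'\in\cK'}\omega_{\bK'}^2=1 .
\end{equation}

\subsection{Piecewise linear trial functions}

For an integer $l\geq2$, triangulate the plane by the lines on which $x_1$, $x_2$ or $x_1-x_2$ belongs to $\frac1{2l}\Z$. This triangulation is $G$-invariant. After two barycentric subdivisions, it descends to a triangulation of $\Sigma$ on which $\sG$ acts simplicially. For real $\phi$ and $\delta>0$, define
\[
\phi_\delta={\rm sgn}(\phi)\,\max(|\phi|-\delta,0).
\]

\begin{lemma}\label{lem:trial}
Fix $\bK\in\cK$. For large $l$ there are a space $W\subset\cX_+(\bK)$ of continuous piecewise linear functions, of dimension $N_+(\bK)$, and a number $\delta>0$, such that $Q(\phi_\delta)<0$ for all $\phi$ in the $L^2$ unit sphere $S$ of $W$.
\end{lemma}

\begin{proof}
Smooth functions are dense in $\cX_+(\bK)$. Their piecewise linear interpolants have the same symmetries and converge in $H^1(\Omega)$ as $l\to\infty$. Hence $Q$ is negative definite on some piecewise linear space $W$ of the stated dimension. Truncation does not increase the gradient term of $Q$, and $|\phi^2-\phi_\delta^2|\le2\delta|\phi|$. So $Q(\phi_\delta)\le Q(\phi)+C\delta$ on the compact set $S$.
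\end{proof}

\noindent We fix such a triangulation. Subcomplexes of $\Sigma$ are always closed and nonempty.

\subsection{Small subcomplexes and their hulls}

\begin{lemma}\label{lem:fill}
Let $D$ be a connected subcomplex of $\Sigma$, and let $U$ be a component of $\Sigma\setminus D$. Then $\Sigma\setminus U$ is a contractible subcomplex.
\end{lemma}

\begin{proof}
The set $U$ is open and is a union of open simplices, so its complement is a subcomplex. That complement is connected, since the closure of every component of $\Sigma\setminus D$ meets $D$. Since $U$ is connected, Alexander duality gives $H_1(\Sigma\setminus U)=0$. A proper subcomplex of $\Sigma$ collapses to a graph, which here must be a tree.
\end{proof}

\begin{lemma}\label{lem:two}
Any two connected $\sG$-invariant subcomplexes of $\Sigma$ intersect.
\end{lemma}

\begin{proof}
Suppose $D$ and $D'$ are disjoint. The component $U$ of $\Sigma\setminus D$ containing $D'$ is invariant. So $\Sigma\setminus U$ is an invariant subcomplex with Euler characteristic $1$. But $\sG$ has no fixed point, hence no invariant simplex. Every orbit of simplices therefore has $2$ or $4$ elements, and the Euler characteristic is even. This is a contradiction.
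\end{proof}

Call a connected subcomplex $D$ {\it small} if every $g\in\sG$ satisfies either $gD=D$ or $gD\cap D=\emptyset$, and the second alternative holds for some $g$. Let $\cD$ be the finite set of small subcomplexes, ordered by inclusion.

\begin{lemma}\label{lem:hull}
Each $D\in\cD$ is contained in a contractible subcomplex $\hat D$, its {\it hull}, such that:
\begin{enumerate}
\item $\widehat{gD}=g\hat D$ for all $g\in\sG$, and $D\subset D'$ implies $\hat D\subset\hat D'$;
\item if $gD\cap D=\emptyset$, then $g\hat D\cap\hat D=\emptyset$;
\item if $gD=D$ and $g\neq0$, then $\hat D$ contains exactly one fixed point of $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g$ with $gD\cap D=\emptyset$. Let $U$ be the component of $\Sigma\setminus D$ containing $gD$, and put $\hat D=\Sigma\setminus U$. This set is contractible by Lemma \ref{lem:fill}. It is connected, it avoids $gD$, and it contains $D=g(gD)\subset gU$. Since $gU$ is a component of $\Sigma\setminus gD$, we get $\hat D\subset gU=\Sigma\setminus g\hat D$.

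Thus $\hat D$ and $g\hat D$ are disjoint compact sets of equal area, and they do not cover the connected space $\Sigma$. So $U$ is the unique component of $\Sigma\setminus D$ having more than half of the total area. This description does not involve $g$. Parts 1 and 2 follow.

In part 3, the set $\hat D$ is $g$-invariant and contractible, so it contains a fixed point of $g$ by the Lefschetz theorem. Choose $h\in\sG$ with $hD\cap D=\emptyset$. It exchanges the two fixed points of $g$, so by part 2 only one of them lies in $\hat D$.
\end{proof}

Let $|\cD|$ be the simplicial complex whose vertices are the elements of $\cD$ and whose simplices are the chains $D_0\subset\dots\subset D_r$. The group $\sG$ acts on it. An element which preserves a chain preserves each of its members.

\begin{proposition}\label{prop:select}
There is a continuous $\sG$-equivariant map $f:|\cD|\to\Sigma$.
\end{proposition}

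\begin{proof}
We construct $f$ so that the simplex $D_0\subset\dots\subset D_r$ is mapped into $\hat D_r$.

Suppose first that the simplex is preserved by some $g\ne0$. This $g$ is unique, because the $D_i$ are small. By Lemma \ref{lem:hull}, the nested sets $\hat D_i$ all contain the same fixed point of $g$. Map the whole simplex to that point. This rule is equivariant and consistent on faces.

The group acts freely on the set of remaining simplices. Treat them in order of increasing dimension, one from each orbit. The boundary of such a simplex is already mapped into the contractible set $\hat D_r$. Extend $f$ over the simplex with values in $\hat D_r$, and over its orbit by equivariance.
\end{proof}

\section{Even states at the half-periods; Proof of Theorem \ref{thm:count}}\label{sec:pf1}

The last assertion of the theorem follows by moving the origin. Fix $\bK\in\cK$ with $N_+(\bK)\geq1$, and take $W$, $S$ and $\delta$ from Lemma \ref{lem:trial}.

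Let $\phi\in S$ and $t>0$. Consider the subcomplex of $\Sigma$ formed by the simplices all of whose vertices satisfy $\phi>t$. We call its components the {\it positive $t$-cores} of $\phi$. The {\it negative $t$-cores} are the positive $t$-cores of $-\phi$. Within each simplex, the set $\{\phi>t\}$ is convex, and it contains a vertex if it is nonempty. Hence every component of $\{|\phi|>t\}$ contains exactly one $t$-core.

The $t$-cores are pairwise disjoint, and $\sG$ permutes them. So each $t$-core is either small or $\sG$-invariant.

\subsection{Removing the invariant core}\label{sec:median}

Let $t_+(\phi)$ be the supremum of those $t>0$ for which $\phi$ has an invariant positive $t$-core. Put $t_+(\phi)=0$ if there is no such $t$. Define
\[
\zeta(\phi)=t_+(\phi)-t_+(-\phi),\qquad Z=\{\phi\in S:\zeta(\phi)=0\}.
\]
A core which contains an invariant subcomplex is itself invariant. Also, if $\|\phi-\phi'\|_\infty\le\epsilon<t$, then each positive $t$-core of $\phi$ lies in a positive $(t-\epsilon)$-core of $\phi'$. It follows that $t_+$ is continuous. So $\zeta$ is continuous and odd.

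By Lemma \ref{lem:two}, $t_+(\phi)$ and $t_+(-\phi)$ cannot both be positive. Therefore
\begin{equation}\label{eq:small}
\text{if $\phi\in Z$, then for every $t>0$ all $t$-cores of $\phi$ are small.}
\end{equation}
If $\bK\ne\bG$, some element of $\sG$ reverses the sign of $\phi$. In that case no core is invariant, and $Z=S$.

\subsection{Transferring a function to the other half-periods}

Let $\phi\in Z$, and let $y\in\Sigma$ satisfy $|\phi(y)|>\delta$. For $0<t<\delta$, let $D_t(\phi,y)$ be the $t$-core in the component of $\{|\phi|>t\}$ which contains $y$. These cores shrink as $t$ increases, so by \eqref{eq:small} they form a chain in $\cD$. Define $b(\phi,y)\in|\cD|$ to be the point whose barycentric coordinate at the vertex $D$ is
\[
\delta^{-1}\,\bigl|\{t\in(0,\delta):D_t(\phi,y)=D\}\bigr| .
\]

\begin{lemma}\label{lem:b}
\begin{enumerate}
\item $b(\phi,\cdot)$ is constant on each component of $\{|\phi|>\delta\}$.
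\item $b(-\phi,y)=b(\phi,y)$, and $b(\phi,gy)=g\,b(\phi,y)$ for $g\in\sG$.
\item For fixed $y$, the map $\phi\mapsto b(\phi,y)$ is continuous on $\{\phi\in Z:|\phi(y)|>\delta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts 1 and 2 follow from the definition. For part 3 we may assume $\phi(y)>\delta$. A simplex containing $y$ has a vertex $a$ with $\phi(a)>\delta$. For all $\phi'\in Z$ near $\phi$, the core $D_t(\phi',y)$ is the positive $t$-core of $\phi'$ containing $a$. It depends only on the set of vertices at which $\phi'>t$. This set is the same for $\phi$ and $\phi'$, except for $t$ in a set of measure at most $\nu\|\phi-\phi'\|_\infty$, where $\nu$ is the number of vertices.
\end{proof}

With $\omega_{\bK'}$ from \eqref{eq:omega} and $f$ from Proposition \ref{prop:select}, define for $\bK'\in\cK'$
\begin{equation}
\Phi_{\bK'}[\phi](y)=\phi_\delta(y)\;\omega_{\bK'}\bigl(f(b(\phi,y))\bigr)\quad\text{if }|\phi(y)|>\delta,
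\end{equation}
and $\Phi_{\bK'}[\phi](y)=0$ otherwise. On each of the finitely many components of $\{|\phi|>\delta\}$, this function is a constant multiple of $\phi_\delta$. It is therefore Lipschitz. By equivariance, $\Phi_{\bK'}[\phi]\in\cX_+(\bK+\bK')$. On each component the squares of the three constants sum to one, so
\begin{equation}\label{eq:energy}
\sum_{\bK'\in\cK'}Q\bigl(\Phi_{\bK'}[\phi]\bigr)=Q(\phi_\delta)<0 .
\end{equation}
The map $\phi\mapsto\Phi_{\bK'}[\phi]$ is odd. By Lemma \ref{lem:b} and dominated convergence, it is continuous from $Z$ to $L^2(\Omega)$.

\subsection{The Borsuk-Ulam argument}

Let
\[
d=\sum_{\bK'\in\cK'}N_+(\bK+\bK')=\sum_{\bK''\in\cK\setminus\{\bK\}}N_+(\bK'').
\]
For each $\bK'\in\cK'$, take the inner products of $\Phi_{\bK'}[\phi]$ with a basis of the eigenfunctions in $\cX_+(\bK+\bK')$ having eigenvalue below $E$. Together these numbers define a continuous odd map $F:Z\to\R^d$.

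If $F(\phi)=0$, then all three terms on the left of \eqref{eq:energy} are nonnegative, which is impossible. So $F$ has no zero.

If $\bK\neq\bG$, then $Z=S$, and the Borsuk-Ulam theorem gives $N_+(\bK)\le d$. If $\bK=\bG$, extend $F$ continuously from the closed symmetric set $Z$ to $S$, and replace the extension by its odd part. Then $(\zeta,F):S\to\R^{d+1}$ is continuous, odd and nowhere zero. Hence $N_+(\bG)\le d+1$. This proves Theorem \ref{thm:count}. \qed

\section{Symmetric Wannier bases; Proof of Theorem \ref{thm:wannier}}\label{sec:pf2}

By Proposition \ref{prop:frames}, we must prove \eqref{eq:atomic} and show that $\cV$ is a sum of bundles $\cL_{\bc,p}$. The last assertion of the theorem then follows, because the invariants \eqref{eq:m} are additive.

\subsection{The inequality for $m_\bc$}

Insert $\chi(\bK)=n-2N_-(\bK)$ in \eqref{eq:m}. This shows that $m_\bc$ differs by an integer from $\frac12\sum_\bK N_-(\bK)$. So $m_\bc\in\Z$, by Proposition \ref{prop:class}. Also,
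\begin{equation}\label{eq:cong}
\sum_\bc m_\bc=\chi(\bG)\equiv n\pmod 2 .
\end{equation}

We show that $\sum_\bc\epsilon_\bc m_\bc\le n$ for every choice of four signs $\epsilon_\bc$. If the product of the signs is $+1$, then by \eqref{eq:inv} the sum equals $\pm\chi(\bK)$ for some $\bK$. It is therefore at most $n$.

Suppose the product is $-1$, and choose $\bc$ with $\epsilon_\bc=-1$. The other three signs have product $+1$. So there is $\bK\in\cK$ with $\epsilon_{\bc'}=e^{2i\bK\cdot(\bc'-\bc)}$ for all $\bc'\ne\bc$. The number of states at $\bK'$ which are even about $\bc$ is
\[
N_+^\bc(\bK')=\tfrac12\bigl(n+e^{2i\bK'\cdot\bc}\chi(\bK')\bigr).
\]
The sum of these four numbers is $2n+2m_\bc$. Theorem \ref{thm:count}, applied about $\bc$, now gives
\[
1\ \ge\ 2N_+^\bc(\bK)-\sum_{\bK'\in\cK}N_+^\bc(\bK')
=e^{2i\bK\cdot\bc}\chi(\bK)-2m_\bc-n
=\sum_{\bc'}\epsilon_{\bc'}m_{\bc'}-n .
\]
The right side is even, by \eqref{eq:cong}. Hence it is at most $0$. This proves \eqref{eq:atomic}.

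\subsection{The case where both parities occur at some half-period}

For each $\bc$, take $|m_\bc|$ copies of $\cL_{\bc,\,{\rm sgn}\,m_\bc}$. Add $\frac12(n-\sum|m_\bc|)$ copies of $\cL_{{\bm 0},+}\oplus\cL_{{\bm 0},-}$. This number is a nonnegative integer, by \eqref{eq:atomic} and \eqref{eq:cong}. The direct sum has rank $n$ and the same invariants $m_\bc$ as $\cV$. By \eqref{eq:inv} it has the same numbers $N_\pm(\bK)$. By Proposition \ref{prop:class}, it is isomorphic to $\cV$.

\subsection{The case where each half-period has a single parity}\label{sec:pure}

Here parities do not determine the bundle. For instance, they do not detect an even Euler number when $n=2$. We construct $n-1$ orbitals directly.

Since $|\chi(\bK)|=n$ for all $\bK$, \eqref{eq:inv} gives $\sum m_\bc^2=n^2$. By \eqref{eq:atomic}, one $m_\bc$ equals $\pm n$ and the others vanish. Move the origin to that center. Then all states at all four half-periods have the same parity, which is even by \eqref{eq:ground}. Thus
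\begin{equation}\label{eq:pure}
N_+(\bG)=n,\qquad N_-(\bK)=0\quad\text{for all }\bK\in\cK .
\end{equation}

Take $W\subset\cX_+(\bG)$, $S$ and $\delta$ from Lemma \ref{lem:trial}. We now regard $\phi\in S$ as a function on the plane. Its {\it nodal domains} are the components of $\{\phi\ne0\}$ in $\R^2$. They form finitely many $G$-orbits. Call a nodal domain $D$ {\it binding} if the set $G\cdot D$ contains the support of a continuous function $h\in\cX_+(\bG)$ with $Q(h)<0$. Call a nonempty connected open set $D\subset\R^2$ a {\it ring} if $D=-D$.

\begin{lemma}\label{lem:binding}
Every $\phi\in S$ has a binding nodal domain which is a ring.
\end{lemma}

\begin{proof}
The negative number $Q(\phi_\delta)$ is the sum, over the orbits of nodal domains, of $Q(\phi_\delta1_{G\cdot D})$. So some domain $D$ is binding, with $h=\phi_\delta1_{G\cdot D}$.

Let $G_D$ be the stabilizer of $D$, and let $\iota$ be the map $\bx\mapsto-\bx$. Suppose that the class of $\iota$ in $G/2\Z^2\cong(\Z/2\Z)^3$ is not in the image of $G_D$. Then there is a homomorphism $\eta:G\to\{\pm1\}$ which is trivial on $G_D$ and has $\eta(\iota)=-1$. Define $h'=\eta(g)h$ on $gD$, and $h'=0$ outside $G\cdot D$. Then $h'\in\cX_-(\bK)$ for some $\bK$, and $Q(h')=Q(h)<0$. This contradicts \eqref{eq:pure}.

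So $G_D$ contains a map $\bx\mapsto-\bx+2\bv$. The domain $D-\bv$ is then a binding ring.
\end{proof}

For a ring $D$, put $r(D)=\sup_{\bx\in D}|\bx|\in(0,\infty]$. We also choose a closed path $\gamma\subset D$, called a {\it marker}. If ${\bm 0}\in D$, the marker is the constant path at ${\bm 0}$. Otherwise it is a path from some $\bx$ to $-\bx$, followed by its negative. In the second case it has odd winding number about ${\bm 0}$.

\begin{lemma}\label{lem:order}
Let $D,D'$ be disjoint rings with markers $\gamma,\gamma'$. If ${\rm dist}({\bm 0},\gamma)\le{\rm dist}({\bm 0},\gamma')$, then $r(D)<r(D')$.
\end{lemma}

\begin{proof}
The segment from ${\bm 0}$ to a nearest point of $\gamma$ does not meet $\gamma'$. So $\gamma'$ has odd winding number about that point, and hence about every point of $D$. It follows that $r(D)\le\max_{\gamma'}|\bx|<r(D')$.
\end{proof}

Thus any family of disjoint rings is totally ordered by $r$, and this order can be read off from the markers. Every ring except the largest is bounded.

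\begin{lemma}\label{lem:alt}
Some $\phi\in S$ has at least $n$ binding rings among its nodal domains.
\end{lemma}

\begin{proof}
Let $U_j^\pm$ be the set of $\phi\in S$ which have binding rings $D_1,\dots,D_j$, with $r(D_1)<\dots<r(D_j)$, on which the sign of $\phi$ alternates, starting with $\pm$. Then $U_j^-=-U_j^+$. By Lemma \ref{lem:binding}, $U_1^+\cup U_1^-=S$.

These sets are open. Indeed, let $h_i$ be a function showing that $D_i$ is binding. Its support is compact modulo $G$. So there is a compact connected set $C_i=-C_i\subset D_i$ which contains the marker of $D_i$ and satisfies ${\rm supp}\,h_i\subset G\cdot C_i$. For $\phi'$ near $\phi$, the set $C_i$ lies in a nodal domain of $\phi'$ of the same sign, and this domain is a binding ring. Consecutive domains have opposite signs, so they are disjoint. Their order is unchanged: the proof of Lemma \ref{lem:order} applies to the old markers, which lie in the new domains.

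Next, $U_j^+\cap U_j^-\subset U_{j+1}^+\cup U_{j+1}^-$. To see this, take two alternating sequences which start with opposite signs. Place the smaller of their two first terms in front of the other sequence.

Suppose that $U_n^\pm$ are empty. For $1\le j\le n-1$, put
\[
F_j(\phi)={\rm dist}(\phi,S\setminus U_j^+)-{\rm dist}(\phi,S\setminus U_j^-),
\]
where the distance to the empty set is $1$. Each $F_j$ is continuous and odd. Given $\phi$, let $j$ be the largest index with $\phi\in U_j^+\cup U_j^-$. Then $j\le n-1$, and $\phi$ lies in exactly one of the two open sets. So $F_j(\phi)\neq0$. We have obtained a continuous odd map $S\to\R^{n-1}\setminus\{0\}$. Since $\dim W=n$, this contradicts the Borsuk-Ulam theorem.
\end{proof}

Take $\phi$ from Lemma \ref{lem:alt}. It has $n-1$ bounded binding rings $D_1,\dots,D_{n-1}$, with associated functions $h_1,\dots,h_{n-1}$. The domains $D_j+\bv$, for $j\le n-1$ and $\bv\in\Z^2$, are pairwise disjoint. For if $D_i=D_j+\bv$, then symmetry gives $D_j+\bv=D_j-\bv$, and boundedness forces $\bv={\bm 0}$ and $i=j$.

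Put $u_j=h_j1_{D_j}$. These functions are real, even and compactly supported, and their translates have disjoint supports. For every $\bk$ and all complex numbers $a_j$,
\[
Q\Bigl(\sum_ja_j\hat u_j(\bk)\Bigr)=\sum_j|a_j|^2Q(h_j),
\]
which is negative unless all $a_j$ vanish. Since $Q\ge0$ on the kernel of $\Pi(\bk)$, the vectors $\Pi(\bk)\hat u_j(\bk)$ are linearly independent for every $\bk$. By \eqref{eq:sym}, they span a subbundle of $\cV$ isomorphic to $n-1$ copies of $\cL_{{\bm 0},+}$.

The orthogonal complement of this subbundle is a $\cP$-bundle of rank one, which is even at all four half-periods. By Proposition \ref{prop:class}, it is isomorphic to $\cL_{{\bm 0},+}$. This completes the proof of Theorem \ref{thm:wannier}. \qed

\section{Dirac points; Proof of Corollaries \ref{cor:euler} and \ref{cor:square}}\label{sec:dirac}

\begin{proof}[Proof of Corollary \ref{cor:euler}]
Let $w_1,\dots,w_n$ be a symmetric Wannier basis. Let $\Pi_j$ be the orthogonal projection onto the closed span of the translates of $w_j$. It commutes with $G$ and $\cC$. Choose numbers $e_1<\dots<e_n<E$ and put
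\[
L^{(s)}=L+s\Bigl(\sum_je_j\Pi_j-L\Pi\Bigr),\qquad 0\le s\le1 .
\]
On $\ker\Pi$ this operator equals $L$. On ${\rm Ran}\,\Pi$ it is a convex combination of two operators with spectrum below $E$. So the gap stays open. At $s=1$ the lowest $n$ bands are the constants $e_j$. This proves part 1.

For part 2, $\cV$ is a sum of two line bundles. It therefore has an orientation-reversing automorphism, and its Euler number $e$ satisfies $e=-e$. The traceless part of $L_\bk|_{\cV_\bk}$ is a section of the bundle of traceless symmetric endomorphisms of $\cV$. That is an oriented plane bundle with Euler number $\pm2e=0$. The indices of the zeros of the section therefore sum to zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:square}]
The numbers $N_\pm(\bK)$ do not change while the gap stays open, so we may compute them at $s=0$. The square of the rotation is $\cP$. Hence both states at $\bM$ are odd, and $\chi(\bM)=-2$. Rotation also gives $\chi(\bX)=\chi(\bY)$. By Proposition \ref{prop:class}, $N_-(\bG)$ is then even, and by \eqref{eq:ground} it is zero. Formula \eqref{eq:m} yields
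\[
m_{(1/2,0)}=m_{(0,1/2)}=1,\qquad m_{(0,0)}=-m_{(1/2,1/2)}=\tfrac12\chi(\bX).
\]
Since $n=2$, Theorem \ref{thm:wannier} forces $\chi(\bX)=0$, and it determines the centers and parities of the Wannier functions. By \eqref{eq:frame}, the determinant of the resulting frame changes sign under $\bk\mapsto\bk+(2\pi,0)$. So $\cV$ is not orientable.
\end{proof}

\appendix

\section{From frames to Wannier functions; Proof of Proposition \ref{prop:frames}}\label{app:frames}

A symmetric Wannier basis gives the required isomorphism through \eqref{eq:sym} and \eqref{eq:frame}.

Conversely, an isomorphism gives a continuous frame $s_1,\dots,s_n$ of $\cV$ obeying \eqref{eq:frame}. The functions $\overline{\theta}_{p_j}e^{-i\bk\cdot\bc_j}s_j(\bk)$ are periodic, form a basis of ${\rm Ran}\,\Pi(\bk)$, and satisfy \eqref{eq:sym}. So they are the transforms $\hat f_j$ of real functions $f_j\in L^2(\R^2)$ with $f_j(2\bc_j-\bx)=p_jf_j(\bx)$.

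Consider the norm $\sup_\bk\|\hat f(\bk)\|_{L^2(\Omega)}$. It is invariant under $G$ and $\cC$. By Fej\'er's theorem, $f_j$ is a limit in this norm of compactly supported functions. Taking real parts and symmetrizing about $\bc_j$, we obtain compactly supported approximations $g_j$ with the same symmetries as $f_j$. If they are close enough, the vectors $\Pi(\bk)\hat g_j(\bk)$ form a basis of ${\rm Ran}\,\Pi(\bk)$ for every $\bk$. Their Gram matrix $J(\bk)$ is then positive definite, periodic and real-analytic.

It follows that the translates of the functions $\Pi g_j$ form a Riesz basis of ${\rm Ran}\,\Pi$. Let $B$ be its frame operator. This basis is fixed by $\cC$ and permuted up to sign by $G$, so $B$ commutes with $\cC$ and $G$. The functions $w_j=B^{-1/2}\Pi g_j$ therefore satisfy conditions 1 and 3 of Definition \ref{def:W}, and they are real. Finally,
\[
\hat w_j(\bk)=\sum_i\Pi(\bk)\hat g_i(\bk)\,\bigl(J(\bk)^{-1/2}\bigr)_{ij}
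\]
is real-analytic and periodic, with values in $L^2(\Omega)$. Its Fourier coefficients are the restrictions of $w_j$ to the translates of $\Omega$, and they decay exponentially. This gives condition 2. \qed

\section{Classification by parities; Proof of Proposition \ref{prop:class}}\label{app:class}

Give each bundle a $\cP$-invariant metric.

{\it Part 1.} Passing to the determinant bundle, we may assume that the rank is one. Let $p(\bK)$ be the parity at $\bK$. Choose a continuous unit section $s(t)$ over the segment $(t,0)$, $0\le t\le\pi$. Extend it continuously by $s(-t)=p(\bG)\cP s(t)$. Then $s(-\pi)=p(\bG)p(\bX)s(\pi)$. So the holonomy around the circle $k_2=0$ is $p(\bG)p(\bX)$. In the same way, the holonomy around $k_2=\pi$ is $p(\bY)p(\bM)$. The two circles are homotopic, so the product of the four parities is $1$.

{\it Part 2.} Translation by a half-period commutes with $\bk\mapsto-\bk$ on $\T^*$. So, if $n\ge2$, we may assume that both parities occur at $\bG$.

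At each half-period, there are isometries between the two fibers which commute with $\cP$. They occur in both components of the space of all isometries, since we may change the sign of one eigenvector. We can therefore choose a continuous isometry $u(\bk)$ along the three segments $\bG\to\bX\to\bM\to\bY$ which commutes with $\cP$ at these four points. Extend it by $u(-\bk)=\cP u(\bk)\cP$. It is now defined on the boundary of the rectangle $\mathcal R=[-\pi,\pi]\times[0,\pi]$.

Trivialize both bundles over $\mathcal R$, so that $u$ becomes a loop in $O(n)$. If this loop is null-homotopic, then $u$ extends over $\mathcal R$, and over $-\mathcal R$ by symmetry. This settles the case $n=1$.

Let $n\geq2$. Over a short segment $(t,0)$, $|t|\le t_0$, trivialize the first bundle so that $\cP$ acts by $(t,\xi)\mapsto(-t,P\xi)$, with a constant matrix $P$. Let $R(\alpha)$ be the rotation through the angle $\alpha$ in a plane spanned by one even and one odd eigenvector of $P$. Then $PR(\alpha)P=R(-\alpha)$. For $j\in\Z$, replace $u(t,0)$ on this segment by
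\[
u(t,0)\,R\bigl(\pi j(1+t/t_0)\bigr).
\]
The new $u$ is continuous and still commutes with $\cP$. The class of the loop has changed by $j$ times a generator of the cyclic group $\pi_1(SO(n))$. For a suitable $j$, the loop is null-homotopic. \qed

\end{document}
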